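\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\side}{side}

\begin{document}

\title{Conformal mating of almost every pair of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the quadratic mating conjecture almost everywhere with respect to harmonic measure: for almost every pair of points on the boundary of the Mandelbrot set that are not in conjugate limbs, the two polynomials are conformally mateable. Both Julia sets are dendrites with dense critical orbits. The result follows from explicit recurrence conditions on the two external angles, under which we show that slow mating has bounded geometry.
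\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation \& Background}
We study the problem of gluing two polynomial Julia sets into the Riemann sphere. Let $p_1,p_2$ be polynomials of the form $z^2+c$ with connected and locally connected filled Julia sets $K_1,K_2$. Following A.~Douady and J.~Hubbard, identify the landing point of the ray of angle $t$ in $K_1$ with that of the ray of angle $-t$ in $K_2$. The map induced on the quotient is the \emph{topological mating}. The polynomials are \emph{conformally mateable} if this map is conjugate to a rational map by an orientation-preserving homeomorphism that is conformal on the interiors of $K_1$ and $K_2$. This fails when the parameters lie in complex conjugate limbs of the Mandelbrot set $\mathcal M$. The \emph{quadratic mating conjecture} asserts that there is no other obstruction (see \cite{M1} and \cite[Conjecture~2.4]{J}).

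M.~Rees, Tan Lei and M.~Shishikura proved the conjecture for postcritically finite polynomials, using Thurston's theorem \cite{Tan,Sh}. P.~Ha\"issinsky and Tan Lei extended it to geometrically finite polynomials \cite{HT}. M.~Yampolsky and S.~Zakeri mated Siegel polynomials of bounded type \cite{YZ}; see also \cite{BV,FZ}. Matings with $z^2-1$ were constructed with puzzles in \cite{AY,D}. We refer to \cite{J,PM} for surveys. In all these results one of the two polynomials is postcritically finite or has a non-repelling cycle.

Such polynomials have zero harmonic measure on $\partial\mathcal M$. S.~Smirnov \cite{Sm} and J.~Graczyk and G.~\'Swi\c atek \cite{GSw} showed that for almost every angle $\theta$ the parameter ray lands at a Collet--Eckmann parameter $c(\theta)$. The Julia set is then a dendrite whose complement is a H\"older domain \cite{GSm}; a proof by conformal welding is given in \cite{H}. For two such polynomials the postcritical sets are dense, so Thurston's theorem does not apply. Their mating also has no Fatou component from which to build a puzzle.

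\subsection{Statement of Results}
In Definition~\ref{CG} we introduce \emph{combinatorially generic} pairs of angles. The main requirements are that the two orbits under doubling recur slowly and do not shadow each other.

\begin{theorem}\label{main1}
Let $(\theta_1,\theta_2)$ be combinatorially generic, and suppose that $c(\theta_1)$ and $c(\theta_2)$ are not in conjugate limbs. Then $z^2+c(\theta_1)$ and $z^2+c(\theta_2)$ are conformally mateable. Both critical orbits of the resulting rational map are dense in $\Chat$.
\end{theorem}

\begin{theorem}\label{main2}
Almost every pair of angles is combinatorially generic. Hence, for almost every pair of parameters with respect to harmonic measure on $\partial\mathcal M$, the two polynomials are conformally mateable if and only if they are not in conjugate limbs.
\end{theorem}

Section~\ref{pre} contains the preliminaries and an outline of the proofs. In Section~\ref{top} we construct the topological mating and show that it is expanding. Section~\ref{ann} describes how long annuli are mapped during slow mating. Sections~\ref{bg} and~\ref{div} give criteria for slow mating to have bounded geometry. The two theorems are proved in Section~\ref{final}.

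\section{Preliminaries}\label{pre}
We write $\T=\mathbb R/\Z$, and $\|x\|$ for the distance from $x\in\T$ to $0$. The letters $C$ and $c$ denote large and small positive constants. They may depend on the two polynomials and may change from line to line. The annulus $\{1<|z|<e^{2\pi M}\}$ has modulus $M$.

\subsection{Leaves and matings}
Suppose that $K_1,K_2$ are dendrites with H\"older complements, and that the ray of angle $\theta_i$ lands at the critical value $v_i$ of $p_i$. Let $o_i$ be the critical point. Let $\gamma_1(t)\in K_1$ and $\gamma_2(t)\in K_2$ be the landing points of the rays of angles $t$ and $-t$ respectively. Put $a_1=\theta_1$ and $a_2=-\theta_2$, so that $\gamma_i(a_i)=v_i$. The fibers of $\gamma_i$ are finite \cite{K1}.

A \emph{leaf of type $i$} is a pair $x\ne y$ with $\gamma_i(x)=\gamma_i(y)$. Its \emph{length} is $\|x-y\|$. An \emph{alternating sequence} is a sequence of angles whose consecutive pairs are leaves of alternating types. The \emph{critical angles} $a_i/2$ and $(a_i+1)/2$ cut $\T$ into two open \emph{halves of type $i$}. If $\theta_i$ is strictly preperiodic, two distinct angles whose orbits lie in the same half at all times form a leaf \cite{BK}.

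Let $S$ be the sphere obtained from $\T\times(0,1)$ by attaching $K_1$ at $y=0$ via $\gamma_1$ and $K_2$ at $y=1$ via $\gamma_2$. Define a branched covering $G\colon S\to S$ by
\[
G=p_i\ \text{on }K_i,\qquad G(t,y)=(2t,y).
\]
Its periodic points are dense. Let $\pi\colon S\to\Sigma$ be the quotient by the equivalence relation generated by the closures of the rays $\{t\}\times(0,1)$. Then $G$ induces the topological mating $g\colon\Sigma\to\Sigma$. We put $\gamma(t)=\pi(t,1/2)$.

The next theorem restates A.~Epstein's criterion in terms of leaves (\cite[Propositions~4.3 and~4.12]{PM}, \cite[Section~2.3]{J}). Its second part combines that criterion with the Rees--Shishikura--Tan theorem.

\begin{theorem}\label{RST}
\begin{enumerate}
\item If the number of terms of an alternating sequence is bounded, then $\Sigma$ is a sphere and $g$ is a branched covering of degree two.
\item If $\theta_1,\theta_2$ are strictly preperiodic and the parameters are not in conjugate limbs, there is no infinite alternating sequence.
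\end{enumerate}
\end{theorem}

\subsection{Slow mating}
For $n\in\Z$, assign to $(t,y)$ the point of angle $t$ and potential $2^{-n}y$ in the plane of $p_1$, and the point of angle $-t$ and potential $2^{-n}(1-y)$ in the plane of $p_2$. These two charts make $S$ a Riemann sphere $S_n$. This is the \emph{slow mating} (see \cite{PM}). The map $G\colon S_{n}\to S_{n-1}$ is holomorphic. The identity $S_n\to S_{n-1}$ is $2$-quasiconformal off $K_1\cup K_2$, and hence everywhere by \cite{JS}.

Let $z_1,z_2$ be the dividing fixed points of $p_1,p_2$, and let $z_3=(0,1/2)$. These points are fixed by $G$. Let $h_n\colon S_n\to\Chat$ be the conformal map sending them to $0,\infty,1$. Spherical distances in $S_n$ refer to $h_n$.

\subsection{Teichm\"uller distances}
For $m\ge2$ let $P_m=\{G^j(v_i):0\le j<m,\ i=1,2\}$. A homeomorphism $H$ isotopic to the identity rel $P_{m+k}$ has a \emph{$k$-fold lift} $\widetilde H$, which is isotopic to the identity rel $P_m$ and satisfies $G^k\widetilde H=HG^k$. The maps $H\colon S_a\to S_b$ and $\widetilde H\colon S_{a+k}\to S_{b+k}$ have the same dilatation. Among maps $S_a\to S_b$ isotopic to the identity rel $P_m$, the \emph{extremal} one has the least dilatation, which we denote by $e^{2d_m(a,b)}$. Thus
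\[
d_m(a+k,b+k)\le d_{m+k}(a,b)\le|a-b|.
\]
A Jordan curve or annulus is \emph{essential rel $P$} if both of its complementary components contain at least two points of $P$.

We use Teichm\"uller's displacement theorem \cite{Te} in the following weak form. If $H\colon S_0\to S_0$ is $K$-quasiconformal and isotopic to the identity rel $P_m$, then the tracks of the geodesic homotopy from the identity to $H$ have hyperbolic length at most $CK$. Hence they also have spherical length at most $CK$, with $C$ independent of $m$.

\subsection{Structure of proofs}
As in \cite{Sm,H}, we first turn recurrence conditions on angles into control of critical points along pullbacks. Every point then has neighborhoods at arbitrarily small scales that map to a fixed scale with bounded degree (compare \cite{PR}). So it suffices to control the spheres $S_n$ at one fixed scale.

Suppose that the distances $d_m(0,n)$ diverge. At record times, chosen as in \cite{Ka}, we construct a function whose level sets almost do not cross their images under the local deck transformations of the iterates of $G$. Comparing a function of small energy with its translates at record scales is also the starting point of \cite{O}. We then find a square on which the function is nearly linear. As in McMullen's argument for invariant line fields \cite{Mc}, the iterates of $G$ on this square look like exponential or elliptic functions.

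Exponentials are excluded by a bound on the folding of long annuli. This bound is special to degree two, and is in the spirit of the Levy cycle argument of \cite{Tan} and the analysis of degenerate maps in \cite{K3}. Elliptic functions force $G$ to approach a Latt\`es map, and we show that slow mating then stays bounded forever.

\section{Combinatorial Genericity and the Topological Mating}\label{top}

\subsection{Definition of combinatorial genericity}
Let $E_i\subset\T$ be the compact set of endpoints of the leaves of type $i$ of length at least $1/4$.

\begin{definition}\label{CG}
The pair $(\theta_1,\theta_2)$ is \emph{combinatorially generic} if the following hold for all $i,i'\in\{1,2\}$.
\begin{enumerate}
\item[(G0)] The orbit of $a_i$ under doubling is equidistributed. The parameter ray of angle $\theta_i$ lands, $K_i$ is a dendrite with H\"older complement, and $\gamma_i^{-1}(v_i)=\{a_i\}$.
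\item[(G1)] For all large $k$ and all $n$,
\[
\#\{1\le t\le n:\|2^ta_i-a_{i'}\|<2^{-k}\}\le2^{-k/2}n.
\]
\item[(G2)] For any dyadic arcs $I,I'$ of the same generation $w$, the following holds for all large $m$. If $0\le j,j'<m$, and either $i\ne i'$ or $|j-j'|\ge w$, then $(2^{t+j}a_i,2^{t+j'}a_{i'})\in I\times I'$ for some $0\le t<\log^2m$.
\item[(G3)] If $i\ne i'$, then $\inf_{t\ge0}2^{\eps t}\dist(2^ta_i,E_{i'})>0$ for every $\eps>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{thin}
Under \textup{(G0)}, the $2^{-n}$-neighborhood of $E_i$ has measure at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
Let $L_n$ be the largest number of pieces into which an arc of $K_i$ is cut by the $2^n-1$ critical points of $p_i^n$. The map $p_i^n$ is injective on each piece, so $L_n$ is submultiplicative. The postcritical points are endpoints of $K_i$, so $K_i$ is not an arc. Since precritical points are dense, $L_n<2^n$ for some $n$. Hence $L_n\le C2^ne^{-cn}$.

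A leaf of length at least $1/4$ separates two of the angles $j/8$. So $\gamma_i(E_i)$ lies in the finite tree spanned by the points $\gamma_i(j/8)$. The angles over one piece share their first $n$ itinerary symbols, so they lie in a union of at most $n$ arcs of total length $2^{-n}$. Each cutting point has two angles. The neighborhood therefore has measure at most $CnL_n2^{-n}$.
\end{proof}

Until the proof of Theorem~\ref{main2} we fix a pair as in Theorem~\ref{main1}. Then $a_1\ne a_2$, and (G1) gives
\begin{equation}\label{slow}
\|2^ta_i-a_{i'}\|\ge c\,t^{-2}\qquad(t\ge1).
\end{equation}
By (G0), every leaf of type $i$ other than the critical diameter lies in one half of type $i$. We also use the following observation. If two angles in one half of type $i$ are at distance more than $1/4$, the short arc between their doubles contains $a_i$.

\subsection{Chains of leaves}
An \emph{$(N,\eps)$-chain} is a sequence of at most $N+1$ angles in which consecutive terms either form a leaf or are at distance at most $\eps$. It is a \emph{link of type $i$} if it uses only leaves of type $i$. In this subsection the constants may depend on $N$.

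\begin{lemma}\label{tip}
An $(N,\eps)$-chain with one term within $d$ of $a_i$ lies within $C(d+\eps)^c$ of $a_i$. For a link of type $i'\ne i$ one can take $c=2/3$.
\end{lemma}

\begin{proof}
By induction along the chain it suffices to bound by $Cd^c$ the length of one leaf with an endpoint at distance $d$ from $a_i$, with $c$ arbitrarily close to $1$ for type $i'$. A leaf of type $i'$ with length in $(2^{-t-2},2^{-t-1}]$ is mapped into $E_{i'}$ by $t$ doublings, so this case follows from (G3).

Suppose that a leaf of type $i$ has length at least $2^{-n}$ and $d\le2^{-30n}$, with $n$ large. We follow it for $10n$ doublings. Its length exceeds $1/4$ at some time before $n$. Suppose that at a time $t\in[n,10n]$ its length is less than $2^{-W}$, where $W$ is a large constant. Let $t-b-1$ be the last earlier time at which the length exceeded $1/4$. The observation above gives $\|2^{t-b}a_i-a_i\|<2^{-(W+b-1)}$. Summing (G1) over $b$, we see that there are at most $n$ such times $t$.

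At the other times $2^ta_i$ is within $2^{-20n}$ of an endpoint of a leaf of type $i$ and length at least $2^{-W}$. These endpoints form a compact null set by Lemma~\ref{thin}. For large $n$ this contradicts equidistribution.
\end{proof}

\begin{lemma}\label{sync}
There are $\delta,A>0$ with the following property. Let $x,y$ be joined by an $(N,\eps)$-link of type $1$ and $y,z$ by one of type $2$, with $\|x-y\|,\|y-z\|\ge2^{-n}$. If $t\ge4n$ and $2^t\eps\le2^{-An}$, then $\|2^t(x-y)\|\ge\delta$ and $\|2^t(y-z)\|\ge\delta$.
\end{lemma}

\begin{proof}
Write the two distances at time $t$ as $2^{-u_t}$ and $2^{-w_t}$, and put
\[
\Phi_t=4|u_t-w_t|+\min(u_t,w_t).
\]
Since $\Phi_0\le4n$, it suffices to prove inductively that $\Phi_{t+1}\le\max(\Phi_t-1,C)$. If $u_t,w_t\ge2$, both decrease by $1$ and we are done.

Suppose that $u_t<2$. Either the first link lies in one half of type $1$, or it has a term within $2^t\eps$ of a critical angle. In both cases Lemma~\ref{tip} and the observation give
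\[
\|2^{t+1}y-a_1\|\le 2^{-u_{t+1}}+C(2^t\eps)^c,
\qquad
2^{-w_{t+1}}\le C\bigl(2^{-u_{t+1}}+(2^t\eps)^c\bigr)^{2/3}.
\]
If also $w_t<2$, the symmetric inequalities hold too. Since $a_1\ne a_2$, one of $u_{t+1},w_{t+1}$ is then bounded, and hence so is the other.

If $w_t\ge2$, then $w_{t+1}=w_t-1\le4n+C$, and for large $A$ we get $1\le u_{t+1}\le\frac32w_t+C$. For bounded $w_t$ this bounds $\Phi_{t+1}$. For large $w_t$ it gives $\Phi_{t+1}\le4w_t-7$, whereas $\Phi_t>4w_t-6$. The remaining case is symmetric.
\end{proof}

\begin{proposition}\label{topmating}
The number of terms of an alternating sequence is bounded. Hence $\Sigma$ is a sphere and $g$ is a branched covering.
\end{proposition}

\begin{proof}
Suppose not. Apply Lemma~\ref{sync} with $N=1$ and $\eps=0$ to longer and longer sequences, and pass to a limit. We obtain an infinite alternating sequence whose leaves keep length at least $\delta$ under all iterates. The leaves of type $i$ with this property form a compact invariant set that does not contain the critical diameter. So each of them lies in one half, at a definite distance from the critical angles.

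These pairs are therefore also leaves for all strictly preperiodic angles close to $\theta_1,\theta_2$. Such angles belong to the same limbs, and this contradicts Theorem~\ref{RST}(2).
\end{proof}

\begin{lemma}\label{hit}
If an $(N,\eps)$-chain joins some $x$ to $x+1/2$, then its double lies within $C\eps^c$ of $a_1$ or of $a_2$.
\end{lemma}

\begin{proof}
Continue the chain periodically, using translation by $1/2$, and group it into links of alternating types. Suppose that both types occur. We claim that some link has its ends within $C\eps^c$ of each other. Otherwise there are examples in which all these distances are at least $2^{-n}$ and $\log(1/\eps)/n\to\infty$. By Lemma~\ref{sync}, their images after $4n$ doublings subconverge to an infinite alternating sequence, which is impossible.

Replace such a link by a single step, increasing $\eps$ to $C\eps^c$, and regroup. After at most $N$ rounds a single link, of some type $i$, joins an angle $x'$ to $x'+1/2$. It cannot stay in one half of type $i$. So it has a term within $C\eps^c$ of a critical angle, and Lemma~\ref{tip} applies.
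\end{proof}

\subsection{Shrinking of pullbacks}
We identify $\Sigma$ with a round sphere. The \emph{$\pi$-diameter} of a subset of $S$ is the diameter of its image in $\Sigma$. We use the names $o_i,v_i,P_m$ also for their images.

The two critical orbits of $g$ are dense, and they are disjoint by (G2). The points $\pi(z_1),\pi(z_2),\pi(z_3)$ are distinct. Indeed, the fibers of $\pi$ are finite trees, so an arc of a fiber joining two of the $z_j$ would be fixed by $G$. This is impossible because no fixed ray lands at $z_1$ or $z_2$.

Fix $r>0$ much smaller than the distances between these finitely many points $\pi(z_j),o_i,v_i$. A \emph{pullback of level $k$} is a component of $g^{-k}(B)$, where $B$ is an open ball of radius at most $10r$. We use the same word for its preimage in $S$.

\begin{proposition}\label{shrink}
If $r$ is small, pullbacks are discs, and their diameters in $\Sigma$ tend to $0$ uniformly with the level. If a pullback of level $k$ contains $v_i$, all angles over it are within $C2^{-ck}$ of $a_i$.
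\end{proposition}

\begin{proof}
A \emph{cluster} is a connected set $Y\subset\Sigma$ given as a union of the $\gamma$-images of finitely many closed arcs. If $g^{-1}(Y)$ is disconnected, its two components are clusters with the same number of arcs, of half the length. Otherwise we say that $Y$ is \emph{hit}. This happens whenever $Y$ contains a critical value. Proposition~\ref{topmating} and Lemma~\ref{hit} give the following.
\begin{itemize}
\item[$(*)$] If a cluster of $N$ arcs of length at most $\eps$ is hit, all angles over it are within $C_N\eps^{c_N}$ of one of $a_1,a_2$.
\end{itemize}

Let $I$ be the arc of small radius $\eta$ about $a_i$. By Lemma~\ref{tip}, $\gamma(I)$ is disjoint from the connected set $\gamma(\T\setminus I')$, where $I'$ is the concentric arc of radius $C\eta^c$. By \eqref{slow}, this connected set contains all critical values of $g^j$ other than $v_i$, as long as $j\le\eta^{-c}$. So $\gamma(I)$ lies in a disc over which every component of $g^j$ has degree two.

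Thus, after the immediate hit, successive preimage components of $\gamma(I)$ are clusters of two arcs, and the next hit comes after $j\ge\eta^{-c}$ steps. By $(*)$ the cluster then lies in the image of an arc of radius $C2^{-cj}$ about $a_1$ or $a_2$, and we start again with that arc. Choose $c_1$ and then $\eta_0$ small. If $\eta\le\min(\eta_0,2^{-c_1k})$, then $j\ge k$, and the new radius is at most $\min(\eta_0,2^{-c_1(k+j)})$.

Now let $x\in\Sigma$. Very short arcs about its finitely many angles give a cluster that is a neighborhood of $x$. We apply $(*)$ at the first hit, decreasing $c_1$ if necessary, and the previous paragraph afterwards. Each preimage component of level $k$ then lies in a cluster of boundedly many arcs of length at most $C2^{-ck}$. If it contains $v_i$, its angles are within $C2^{-ck}$ of $a_i$.

Since $\gamma$ is uniformly continuous and $\Sigma$ is compact, the two estimates follow. For small $r$ no pullback contains both critical values, so all pullbacks are discs.
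\end{proof}

Fix $l$ such that pullbacks of level at least $l$ have diameter at most $r/2$. For a path $\beta$ in $S$, let $\ell(\beta)$ be the least number of subpaths of $\pi$-diameter at most $r$ into which it can be cut.

\begin{corollary}\label{tools}
\begin{enumerate}
\item A lift $\tilde\beta$ of $\beta$ under $G^k$, $k\ge l$, satisfies $\ell(\tilde\beta)\le\lceil2^{-\lfloor k/l\rfloor}\ell(\beta)\rceil$. If $\beta$ has spherical length $L$ in $S_0$, then $\ell(\tilde\beta)\le\lceil C2^{-k/l}(1+L)\rceil$ for all $k\ge0$.
\item A path of spherical length at most $C^{-k-1}$ in $S_0$ lies in a level $k$ pullback of a ball of radius $2r$.
\item A pullback of level at least $\log^2m+C$ contains at most one point of $P_m$.
\item For each $x\in\Sigma$ there are $D$ and infinitely many $k$ such that $g^k$ has degree at most $D$ on the pullback of $B(g^kx,r)$ containing $x$.
\end{enumerate}
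\end{corollary}

\begin{proof}
For (1), join the subpaths in pairs every $l$ steps. For (2), extend $\pi$ along rays to the plane of $p_i$. It semiconjugates $p_i$ to $g$. In the metric $|dz|/(1+|z|)$ it is uniformly continuous, and $p_i$ is Lipschitz.

For (3), choose dyadic arcs $I,I'$ of some generation $w$ whose closures have disjoint $\gamma$-images. For $1\le j<w$ choose $I_j$ such that $I_j$ and $2^jI_j$ have the same property. By (G2), the orbits of two points of $P_m$ are a definite distance apart at some time $t<\log^2m$. Now apply Proposition~\ref{shrink}.

Statement (4) is clear if the orbit of $x$ does not accumulate at a critical point, so assume that it does. Let $U_i\supset U_i'$ be the pullbacks of $B(g^no_i,4r)$ and $B(g^no_i,r)$ containing $o_i$. Suppose that a forward image of $U_i$ of level $k\le n-2$ contains $v_{i'}$. Then $\|2^{n-k-1}a_i-a_{i'}\|\le C2^{-ck}$. By (G1), if $k_0$ is large, the times $n$ at which this happens for some $k\ge k_0$ have upper density less than $1/2$. So for infinitely many $n$ both $U_1$ and $U_2$ have degree at most $2^{k_0+1}$.

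Take such an $n$, large, and let $t$ be the first time with $g^tx\in U_1'\cup U_2'$, say $g^tx\in U_i'$. We claim that $U_i$ pulls back univalently to $x$. Otherwise its pullback at some time $t-k$ contains a critical point $o_j$. Then $g^ko_j\in U_i$, so $k\ge l$. The image of this pullback under $g^n$ has diameter at most $r/2$, so the pullback lies in $U_j'$. This contradicts the choice of $t$. Hence $t+n$ is a time as required.
\end{proof}

\section{Long Annuli under Slow Mating}\label{ann}

\subsection{A normal form}
For $0<\eps\le1$ let $F_\eps(z)=z+\eps^2/z$. Its critical points are $\pm\eps$, and
\begin{equation}\label{jouk}
F_\eps(z)-F_\eps(a)=\frac{(z-a)(z-a^*)}{z},\qquad a^*=\eps^2/a.
\end{equation}
It maps the \emph{outer sheet} $\{|z|>\eps\}$ injectively onto the complement of $[-2\eps,2\eps]$. It is uniformly bi-Lipschitz on $\{|z|\ge2\eps\}$.

\begin{lemma}\label{normal}
For each $n$, the map $G\colon S_n\to S_{n-1}$ has the form $w=F_\eps(z)$. Here $z$ differs from $h_n$ by a rotation, and $w$ differs from $h_{n-1}$ by a M\"obius map from a fixed compact set.
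\end{lemma}

\begin{proof}
Rotate the critical points to $\pm\eps$. Only the compactness needs proof. If it fails, a subsequence of $h_nGh_n^{-1}$ converges to a constant $b$, locally uniformly off at most two points. Two of the fixed points $0,1,\infty$ differ from $b$, so they are the exceptional points. Thus $G$ maps a disc about $b$ compactly into itself. This contradicts the density of periodic points.
\end{proof}

The next lemma takes the place of the absence of Levy cycles. We write $\eps_i$ for the parameter of $G\colon S_{n-i}\to S_{n-i-1}$.

\begin{lemma}\label{trap}
Let $T\ge0$ and $M\ge C^{T+1}$. For $0\le i\le T$ let $\beta_i=G^i(\beta_0)$ be a Jordan curve of diameter at most $e^{-M}$ in $S_{n-i}$, bounding the small closed disc $\Delta_i$. Suppose that $\Delta_0$ contains an annulus of modulus $M$ surrounding $v_1$ and $v_2$, and that $\beta_i\subset\{|z|>2\eps_i\}$ for $i<T$.

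Then there is a branch $\psi$ of $G^{-1}$ on $S\setminus\Delta_0$ whose image misses $\{|z|\le\eps_i\exp(2^{-T}M)\}\subset S_{n-i}$ for all $-1\le i\le T$. The image of this branch meets $\Delta_T$.
\end{lemma}

\begin{proof}
The identity maps between the spheres involved are $2^{T+1}$-quasiconformal. So in $S_{n-i-1}$ the disc $\Delta_0$ is still small, and it contains $\{|w|\le2\eps_i\exp(2^{-T}M)\}$. The outer sheet therefore gives a branch $\psi_i$ that misses the stated disc.

At least two of $z_1,z_2,z_3$ are at a definite distance from $z=0$. Their images are at a definite distance from $w=0$, so they lie outside $\Delta_0$ and are fixed by $\psi_i$. Any two of the $\psi_i$ thus share a fixed point, and they are all one branch $\psi$.

Let $x,x'$ be the two fixed points obtained for $i=-1$. They are at a definite distance from $\beta_0$ in $S_n$. They lie in the image of $\psi$, so the bi-Lipschitz property shows that they are at distance at least $c^{i+1}$ from $\beta_i$ in $S_{n-i}$. Hence in $S_n$ each $\Delta_i$ is separated from $\{x,x'\}$ by an annulus of modulus at least $c2^{-T}M$. Each $\Delta_i$ then meets less than a fraction $1/(T+1)$ of the circular arcs from $x$ to $x'$. So $x$ and $x'$ lie in one component $Y$ of $S\setminus\bigcup\Delta_i$.

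For $i<T$, the map $G$ sends the part of $\Delta_i$ on the outer sheet into $\Delta_{i+1}$. So $\psi(Y)$ misses $\Delta_i$. If the image of $\psi$ also missed $\Delta_T$, we would have $\psi(Y)\subset Y$. A path from $x$ to $x'$ in $Y$ would then have lifts of every order joining $x$ to $x'$. This contradicts Corollary~\ref{tools}(1).
\end{proof}

\subsection{Following an annulus}
We now show that the images of a long annulus break into subexponentially many pieces. Fix $a\in S_n$. Let $X_0$ be the hemisphere centered at $a$ and punctured at $a$, with the flat metric of a half-infinite cylinder.

\begin{proposition}\label{stack}
There are sets $X_0\supset X_1\supset\cdots$ and functions $D_i\colon X_i\to\{1,2,4,\dots,2^i\}$ with the following properties. The constants do not depend on $n$ or $a$.
\begin{enumerate}
\item For $x\in X_i$, the map $G^i$ is injective on the disc of radius $c/D_i(x)$ about $x$. The point $G^i(x)$ lies in a round annulus $\mathcal A_i(x)\subset S_{n-i}$ of modulus $1$. Each circle of $\mathcal A_i(x)$ has a lift of degree $D_i(x)$ that winds once around the cylinder, within distance $C$ of $x$.
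\item For $Y>0$, the $c2^{-i}$-neighborhood of $\{x\in X_i\setminus X_{i+1}:D_i(x)\ge Y\}$ has area at most $C\exp(i^{0.55})/Y$.
\item Let $W$ bound the moduli of the annuli in $S_{n-i}$ that are essential rel a finite set $P$. Consider the points $x\in X_i$ such that $D_i(x)\ge Y$ and some circle of $\mathcal A_i(x)$ is essential rel $P$. Their $c2^{-i}$-neighborhood has area at most $C(W+1)\exp(i^{0.55})/Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{One step.} Call a family of concentric circles a \emph{stack}. Consider a stack with center $a$ and radii $\varrho$ in the coordinate of Lemma~\ref{normal}, and let $M$ be large. Discard the radii $\varrho\ge e^{-M}$. If $|a|\ge2$, the map is uniformly univalent near $a$, and the remaining circles go to the stack about $F_\eps(a)$. If $|a|<2$, discard also the radii within a factor $e^M$ of one of $|a|$, $|a-a^*|$, $\eps$, $\eps^2$. By \eqref{jouk}, the remaining rings are mapped as follows.
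\begin{itemize}
\item If $\varrho\ll|a|$, then $F_\eps(z)-F_\eps(a)$ is close to a multiple of $z-a$ or of $(z-a)^2$, according as $\varrho\ll|a-a^*|$ or $\varrho\gg|a-a^*|$.
\item If $\varrho\gg\max(|a|,\eps)$, then $F_\eps(z)$ is close to $z-a$.
\item If $|a|\ll\varrho\ll\eps$, then $F_\eps(z)$ is close to $\eps^2/(z-a)$.
\end{itemize}
When $|a|<\eps$, call the two rings $\varrho\gg\eps$ and $\max(|a|,\eps^2)\ll\varrho\ll\eps$ \emph{special}. Assign each special ring to its own copy of the stack about $w=0$. Assign all other rings to the \emph{main} stack, about $F_\eps(a)$.

The formulas show that the rings assigned to the main stack have disjoint images, in the same order. In logarithmic coordinates each ring is mapped by multiplication by $\pm1$ or $2$ followed by a translation, with a $C^1$ error $O(e^{-M})$. The discarded rings have total modulus $O(M)$.

\emph{Iteration.} At step $i$ use $M_i=M_0e^{\sqrt i}$, with $M_0$ large. Let $X_i$ be the set of points not discarded in the first $i$ steps, and let $D_i$ be the product of the degrees. The errors are summable. So the derivative of $G^i$ in logarithmic coordinates is comparable to $D_i$, and (1) follows by pulling circles back. Each $x\in X_i$ has a \emph{history}, namely its sequence of stacks. For a fixed history, the point $G^i(x)$ determines all the rings used, so it has at most $D_i(x)$ preimages with that history.

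\emph{Counting histories.} Suppose that $x$ uses a special ring at step $j$. The circle through its image surrounds $v_1,v_2$ with modulus at least $cM_j$. We claim that during the next $c\log M_j$ steps, as long as $x$ is not discarded, its circle does not lie in $\{|z|<10\eps\}$. Indeed, before the first such step all its circles lie in $\{|z|>9\eps\}$ and are mapped with degree one. Lemma~\ref{trap} then gives a contradiction.

During these steps the center of the current stack determines the next stack. A history is therefore determined by a list of special steps whose gaps after step $j$ are at least $c\sqrt j$. Up to step $i$ such a list has at most $C\sqrt i$ entries. So the number $N_i$ of histories satisfies
\[
M_iN_i\le M_i(2i+1)^{C\sqrt i}\le C\exp(i^{0.55}).
\]

Finally, take a set of area $\alpha$ in one stack at step $i$. The part of its preimage with that history and with $D_i\ge Y$ has area at most $C\alpha/Y$. The same holds for $c2^{-i}$-neighborhoods, once all rings are widened by a bounded amount. In (2) we have $\alpha\le CM_i$. In (3) we have $\alpha\le C(W+1)$, because the annulus between two essential circles is essential.
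\end{proof}

\section{Two Criteria for Bounded Geometry}\label{bg}

\begin{definition}
Slow mating has \emph{bounded geometry} if there is $\delta>0$ such that, for all large $n$, every spherical disc of radius $\delta$ in $S_n$ has $\pi$-diameter at most $r/10$.
\end{definition}

\subsection{Bounded Teichm\"uller distances}

\begin{lemma}\label{crit1}
If $d_m(0,n)\le C+m^{1/4}$ for all $m\ge2$ and $n\ge0$, then slow mating has bounded geometry.
\end{lemma}

\begin{proof}
For $k\le n$ let $H_k\colon S_k\to S_n$ be the $k$-fold lift of the extremal map $S_0\to S_{n-k}$ rel $P_{k+2}$. Then $H_n$ is the identity. The map $H_k^{-1}H_{k+1}$ is the $k$-fold lift of a self-map of $S_0$ with dilatation at most $\exp(Ck^{1/4})$. By the displacement theorem, $H_k^{-1}(x)$ and $H_{k+1}^{-1}(x)$ are joined by a $G^k$-lift of a path of length at most $\exp(Ck^{1/4})$.

Concatenating these lifts gives a path $\beta_k$ from $H_k^{-1}(x)$ to $x$. By Corollary~\ref{tools}(1), the numbers $L_k=\ell(G^k\beta_k)$ satisfy $L_k\le\exp(Ck^{1/4})+\lceil L_{k+l}/2\rceil$. Hence $L_k\le\exp(Ck^{1/4})$.

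Fix a large multiple $k$ of $2l$. Then $\ell(G^{k/2}\beta_k)=1$, so $\beta_k$ has $\pi$-diameter at most $r/100$, for all $x$ and $n$. The maps $H_k^{-1}\colon S_n\to S_k$ are uniformly quasiconformal and keep $z_1,z_2,z_3$ uniformly apart. They are therefore equicontinuous, and the lemma follows.
\end{proof}

\subsection{Approach to a Latt\`es map}
A \emph{pillowcase} is a sphere $\CC/\Gamma$, where $\Gamma$ is generated by a lattice $\Lambda$ and a half-turn. Its four branch values are the \emph{corners}. An increasing sequence of such groups gives a \emph{tower} of pillowcases. Its projections map corners to corners. Their critical values are corners, and their critical points are not.

\begin{lemma}\label{affine}
Let $\chi_j\colon\CC/\Gamma_j\to\CC/\Gamma_j'$ be homeomorphisms between two towers that respect the corners and commute with the projections. Then they have a common lift $\tilde\chi$ to $\CC$, and there is a real-linear map $B$ such that $B\Lambda_j=\Lambda_j'$ and $\tilde\chi-B$ is periodic under $\bigcup\Lambda_j$. In particular, if $\bigcup\Lambda_j$ is dense, $\tilde\chi$ is affine.
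\end{lemma}

\begin{proof}
A lift of the first map is a lift of all of them. It conjugates $\Gamma_j$ to $\Gamma_j'$, and hence $\Lambda_j$ to $\Lambda'_j$. These isomorphisms of lattices extend to one linear map $B$.
\end{proof}

\begin{lemma}\label{crit2}
Let $L$ be a map of degree two of a pillowcase $\Chat$, induced by an affine map whose linear part has non-real eigenvalues. If $h_nGh_n^{-1}\to L$ uniformly along some sequence of $n$, then slow mating has bounded geometry.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of quasiconformal maps $\Phi$ fixing $0,1,\infty$ whose Beltrami coefficient lifts to a constant on $\CC$, and for which $\Phi L\Phi^{-1}$ is $2$-quasiregular. The map $L$ acts on the hyperbolic disc of constant coefficients as a nontrivial rotation, so $\mathcal F$ is compact. It contains the identity. Put $k_j=h_{n+j}h_n^{-1}$.

\emph{Claim.} Given $\delta>0$, for $n$ far enough along the sequence, every $k_j$ with $j\ge0$ is uniformly $\delta$-close to $\mathcal F$.

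We may take $\delta$ small. Suppose that the claim fails, and let $j=j(n)$ be the first bad index. If $k_{j-1}$ tends to an element of $\mathcal F$, then $k_j$ tends to its normalized pullback by $L$, which lies in $\mathcal F$. This holds because $k_jk_{j-1}^{-1}$ is $2$-quasiconformal and $G\colon S_{n+j}\to S_{n+j-1}$ is holomorphic. It follows that $j(n)\to\infty$, and that it suffices to show that $k_{j-1}$ subconverges to an element of $\mathcal F$.

Pass to a subsequence so that, for each $i\ge1$, the map $k_{j-i}$ stays $2\delta$-close to some $\Phi_i\in\mathcal F$ and its graph converges. The limit graph has connected fibers $Y_i(x)$ of diameter at most $4\delta$. The rational maps $h_{n+j-i-1}Gh_{n+j-i}^{-1}$ subconverge to a quadratic map $f_i$ close to $\Phi_{i+1}L\Phi_i^{-1}$, and
\[
f_i(Y_i(x))\subset Y_{i+1}(Lx).
\]
The periodic corners of $L$ are topologically repelling and not critical. By the Schwarz lemma, the inverse branches of the $f_i$ along them contract. So $Y_i(x)$ is a point for periodic corners $x$, and hence for all corners.

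These four points include the critical values of the preceding map, and $f_i$ maps them in the same pattern as $L$. So the $f_i$ are the projections of a tower of pillowcases of bounded shape. They expand the flat metrics of area one by $\sqrt2$. A continuum whose images all stay small is therefore a point, and so every $Y_i(x)$ is a point. The same argument for $L$ shows that $Y_i$ is injective.

Thus $k_{j-i}\to Y_i$ uniformly, and the $Y_i$ are homeomorphisms from the tower $L,L,\dots$ to the tower $f_1,f_2,\dots$. By Lemma~\ref{affine} they are affine. Since $Y_1LY_1^{-1}$ is a limit of $2$-quasiregular maps, $Y_1\in\mathcal F$. This proves the claim.

We now work in the coordinate $h_n$. Fix a small $r_1$. Since $L$ is expanding, for $n$ far along the sequence all iterated $G$-preimage components of discs of radius $r_1$ stay small. The critical orbits of $G$ stay near the corners for $N$ steps, where $N$ is as large as we like. So a component of level $k$ is a disc of degree $D\le2^{1+k/N}$. Any two of its points are joined by at most $2D$ lifts of radii of the original disc.

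Fix $n$ with $N\ge2l$. By Corollary~\ref{tools}(1) and Proposition~\ref{shrink}, there is $k$ such that all these components of level $k$ have $\pi$-diameter at most $r/10$. By the claim, with $\delta$ small compared with $r_1$, the maps $G\colon S_{n+j+1}\to S_{n+j}$ form a precompact family of quadratic maps. The claim also shows that uniformly small discs of $S_{n+j}$ lie in discs of radius $r_1$ of $S_n$. So uniformly small discs of $S_{n+j+k}$ lie in components of level $k$, for all $j\ge0$.
\end{proof}

\section{Divergent Teichm\"uller Distances}\label{div}
This section proves the following.

\begin{proposition}\label{key}
Suppose that there is a sequence of triples $(m,n,\eta)$ with $\eta\to0$ and $R=d_m(0,n)\to\infty$ such that, for $J=\lfloor R^{0.8}\rfloor$,
\begin{enumerate}
\item[(a)] $m\le\exp(\log^2R)$;
\item[(b)] $d_{m+i}(0,n-i)\le2R$ for $0\le i\le\min(n,R^2)$;
\item[(c)] $d_{m+J}(0,n-J)+d_{m+i}(0,J-i)\le R+\eta J$ for $0\le i\le J$.
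\end{enumerate}
Then slow mating has bounded geometry.
\end{proposition}

Limits are taken along the sequence, and we pass to subsequences freely. We have $n\ge R$, and we may assume that $\eta\ge R^{-0.1}$. Put $s=\lceil\log^5R\rceil$. By Corollary~\ref{tools}(3), a pullback of level $s$ contains at most one point of $P_{m+i}$ for $i\le R^2$.

\subsection{Essential annuli}

\begin{lemma}\label{moduli}
For $0\le i\le J$, an annulus in $S_{n-i}$ that is essential rel $P_{m+i}$ has modulus at most $\exp(R^{0.6})$.
\end{lemma}

\begin{proof}
Otherwise it contains a concentric ring $\mathcal A$ of modulus $\frac13\exp(R^{0.6})$ in a punctured hemisphere $X_0$. Apply Proposition~\ref{stack} for $j=\min(n-i,\lceil C_1R\rceil)$ steps, with $C_1$ large. By part (2), the set $Z$ of points of $\mathcal A\cap X_j$ far from $\partial\mathcal A$ has area at least $c\exp(R^{0.6})$.

For $x\in Z$, the circles of $\mathcal A_j(x)$ that avoid $P_{m+i+j}$ are essential rel this set. This is because their lifts are essential and $G$ is injective on the postcritical set. By Corollary~\ref{tools}(2), the marked points are $C^{-s}$-separated in $S_0$. So essential annuli in $S_0$ have modulus at most $Cs$. If $j=n-i$, part (3) with $Y=1$ now contradicts the size of $Z$.

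Let $j=\lceil C_1R\rceil$. By (b), the extremal map $H\colon S_{n-i-j}\to S_0$ rel $P_{m+i+j}$ has dilatation at most $e^{4R}$. So we may take $W=Cse^{4R}$ in part (3). Moreover, some circle of $\mathcal A_j(x)$ avoids the marked points and has an $H$-image of length at most $Ce^{2R}$. This image has a lift of degree $D_j(x)$ that is essential, and hence does not lie in a pullback of level $s$. By Corollary~\ref{tools}(1),
\[
C2^{-(j-s)/l}e^{2R}D_j(x)\ge1.
\]
So $D_j\ge e^{5R}$ on $Z$, and part (3) again contradicts the size of $Z$.
\end{proof}

\subsection{A function on a flat square}
Let $H\colon S_n\to S_0$ be extremal rel $P_m$. It is a Teichm\"uller map. In the flat coordinates $(x,y)$ of a quadratic differential $q$ of area one, it stretches $x$ by $e^R$ and $y$ by $e^{-R}$. The zeros of $q$ and the points of $P_m$ are called \emph{singular}. The \emph{width} $\omega(\beta)$ of a path in $S\setminus P_m$ is the infimum of $\int|dx|$ over its homotopy class. The width of a horizontal segment is its length \cite{St}.

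We need one estimate:
\begin{equation}\label{width}
\omega(\beta)\le e^{\eta J-R}\quad\text{if $H(\beta)$ lies in a level $s$ pullback of a ball of radius $2r$.}
\end{equation}
Indeed, inside the pullback of the concentric ball of radius $10r$, the path $H(\beta)$ is surrounded by an annulus of modulus at least $c2^{-s}$ in $S_s$. Its modulus in $S_0$ is at least $c4^{-s}$. The form $d(x\circ H^{-1})$ has energy $e^{-2R}$. So $\beta$ is surrounded by a Jordan curve with $\int|dx|\le C2^se^{-R}$ that encloses at most one marked point. In such a disc every vertical trajectory reaches the boundary \cite{St}, and winding around the marked point costs no width. This gives \eqref{width}.

A \emph{deck germ} of $G^J$ is a local homeomorphism $h$ with $G^Jh=G^J$. It is conformal on $S_n$. For a function $U$ and a flat square $Q$, let $\mu(Q)$ be the average of $\nabla U$ over $Q$.

\begin{lemma}\label{function}
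There are an embedded nonsingular flat square $Q_0$ of side $e^{-5\eta J}$ and a real function $U\in W^{1,2}(Q_0)$ with the following properties.
\begin{enumerate}
\item $|\mu(Q_0)|\ge1/2$ and $\int|\nabla U|^2\le2e^{2\eta J}$.
\item If $h$ is an injective deck germ of $G^J$ between open subsets of $Q_0$, then $\int|dU\wedge d(U\circ h)|\le e^{-R/2}$.
\item If $i\le J$ and $G^i$ is injective on a dyadic subsquare $Q$, then
\[
|\mu(Q)|\side(Q)\le e^{4\eta J}2^{-i/l}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\colon S_{n-J}\to S_0$ be extremal rel $P_{m+J}$, and put $R'=d_{m+J}(0,n-J)$. For $0\le i\le J$ let $E_i\colon S_{n-i}\to S_{J-i}$ be the $(J-i)$-fold lift of $E$, and let $V_i\colon S_{J-i}\to S_0$ be extremal rel $P_{m+i}$. The map $\Psi=H^{-1}V_0E_0$ is isotopic to the identity rel $P_m$.

The map $E_0$ is an affine stretch in the flat coordinates $(\tilde x,\tilde y)$ of the pullback by $G^J$ of the differential of $E$. The form $d(x\circ H^{-1}V_0)$ has energy at most $e^{-2R+2d_m(0,J)}$ on $S_J$. By (c), the locally defined function $X=x\circ\Psi$ therefore satisfies
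\begin{equation}\label{energy}
\int(\partial_{\tilde x}X)^2\,d\tilde x\,d\tilde y\le e^{2\eta J},\qquad
\int(\partial_{\tilde y}X)^2\,d\tilde x\,d\tilde y\le e^{2J-2R}.
\end{equation}

For a $q$-segment $[z,z+v]$ put $N(z,v)=\omega(\Psi[z,z+v])$. Let $\lambda=e^{-3\eta J}$. Cut a long horizontal segment into pieces of length $\lambda$. The widths of their $\Psi$-images add up to at least its length minus the widths of two tracks of the isotopy. The horizontal flow preserves area. So the mean of $N(z,\pm\lambda)$, over $z$ and the two signs, is at least $\lambda$.

The $10\lambda$-neighborhood of the singular points has area at most $Cm\lambda^2$. By \eqref{energy} and Cauchy--Schwarz it contributes $o(\lambda)$ to this mean. Away from the singular points, $\int N(z,v)\,dz\le C|v|e^{\eta J}$, which is $o(\lambda)$ for $|v|\le e^{-5\eta J}$. Hence there is $z_0$ outside this neighborhood such that the averages of
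\[
U(z)=\omega(\Psi[z_0,z])
\]
over the squares of side $e^{-5\eta J}$ centered at $z_0$ and at one of $z_0\pm\lambda$ differ by at least $\lambda/2$. Some intermediate translate $Q_0$ has $|\mu(Q_0)|\ge1/2$.

If $Q_0$ were not embedded, it would lie in a flat cylinder of modulus at least $e^{2\eta J}/2$. Flat cylinders are essential, so Lemma~\ref{moduli} excludes this. The directional derivatives of $U$ are bounded in absolute value by those of $X$, and deck germs have the form $(\tilde x,\tilde y)\mapsto\pm(\tilde x,\tilde y)+\mathrm{const}$. So \eqref{energy} gives (1) and (2).

For (3), note that $V_iE_i\colon S_{n-i}\to S_0$ has dilatation at most $e^{2R+2\eta J}$ by (c). Let $\sigma$ range over the horizontal, or the vertical, segments crossing $Q$. Since $G^i$ is injective on $Q$, the mean spherical length of $V_iE_iG^i(\sigma)$ is at most $Ce^{R+\eta J}$. This path has the $G^i$-lift $\widetilde V_iE_0(\sigma)$, where $\widetilde V_i$ is the $i$-fold lift of $V_i$. By Corollary~\ref{tools}(1) and (2), the lift splits on average into at most $C^s(1+2^{-i/l}e^{R+\eta J})$ paths of the kind appearing in \eqref{width}.

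As a self-map of $S_0$, the map $V_0\widetilde V_i^{-1}$ has dilatation at most $e^{5J}$. So $V_0E_0(\sigma)$ is homotopic to $\widetilde V_iE_0(\sigma)$ together with two tracks of length at most $Ce^{5J}$. By Corollary~\ref{tools}(2) and \eqref{width}, the mean of $\omega(\Psi\sigma)$ is at most $e^{3\eta J}2^{-i/l}+e^{6J-R}$. This bounds the mean increment of $U$ along $\sigma$, and (3) follows.
\end{proof}

\subsection{The best square}
Let $\lev(Q)$ be the level of an open dyadic subsquare $Q$ of $Q_0$. Let $t(Q)$ be the largest $i\le J$ such that $G^i$ is injective on $Q$. Let $e(Q)$ be the average of $1+|\nabla U|^2$ over $Q$, and put $\rho(Q)=|\mu(Q)|^2/e(Q)\le1$. By Lemma~\ref{function}(3) there is an integer $A$ with
\[
t(Q)\le A\bigl(\lev(Q)+\eta J+\log(1/\rho(Q))\bigr).
\]
Put $\xi=\sqrt\eta$, and choose $Q$ that maximizes
\[
\log\rho(Q)+\xi\bigl(t(Q)-2A\lev(Q)\bigr).
\]
The value at $Q_0$ is at least $-C\eta J$. So the maximum exists, and there $\log(1/\rho(Q))$, $\lev(Q)$ and $t=t(Q)$ are all $O(\xi J)$. In particular $t\le J/2$.

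Rescale $Q$ to the unit square centered at $0$. For a dyadic $Q'\subset Q$, let $k(Q')$ be its level in $Q$ and let $\tau(Q')=t(Q')-t\ge0$. By maximality,
\begin{equation}\label{max}
\rho(Q')\le\rho(Q)\exp\bigl(\xi(2Ak(Q')-\tau(Q'))\bigr).
\end{equation}
The function $(\mu,e)\mapsto|\mu|^2/e$ is convex. Hence every finite dyadic partition of $Q$ satisfies
\begin{equation}\label{partition}
\sum|Q'|\exp\bigl(\xi(2Ak(Q')-\tau(Q'))\bigr)\ge1,
\end{equation}
where $|Q'|$ denotes area. In particular, for fixed $k$ and $i$, eventually
\begin{equation}\label{markov}
\text{the squares of level $k$ with $\tau\ge i$ have total area at most $4Ak/i$.}
\end{equation}

Next we show that $U$ is nearly linear on $Q$. Multiply $U$ by a constant, of size at most $e^{CJ}$, so that its average gradient on the unit square is a unit vector. By \eqref{max}, the level $k$ averages of the gradient have mean square at most $e^{2A\xi k}$. So the $k$-th martingale difference has $L^2$-norm at most $(e^{2A\xi k}-1)^{1/2}$. Its $H^{-1/4}$-norm is smaller by a factor $C2^{-k/4}$. Summing over $k$, we see that $U$ converges in $H^{3/4}_{\rm loc}(Q)$, modulo constants, to a nonzero linear function.

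We now take limits of the iterates on $Q$. For each $i\ge0$ choose a conformal coordinate on $S_{n-t-i}$, called the \emph{$i$-th frame}. We choose the frame $0$ so that $G^t|_Q$ converges to a univalent map $\phi_0$. By Lemma~\ref{normal}, we can choose the other frames so that $G$, from frame $i$ to frame $i+1$, converges to a rational map $f_i$ of degree one or two. The convergence is locally uniform off at most one \emph{exceptional} point. Then $G^{t+i}|_Q$ converges off a finite set to $\phi_i=f_{i-1}\circ\dots\circ f_0\circ\phi_0$.

A generic deck germ $h$ of $\phi_i$ is a limit of deck germs of $G^J$. The distributional Jacobian of a pair of functions is continuous on $H^{1/2}_{\rm loc}\times H^{1/2}_{\rm loc}$ \cite{BN}. So Lemma~\ref{function}(2) shows that $h$ preserves the level lines of a nonzero linear function. Thus $h'$ is real, and hence constant. Consequently, any two points with the same image under $\phi_i$ are related by a \emph{symmetry}: a map $h(z)=az+b$ with $a$ real and $\phi_i\circ h=\phi_i$ on $Q\cap h^{-1}(Q)$.

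Symmetries of $\phi_i$ are symmetries of $\phi_{i+1}$. For fixed $i$ they do not accumulate at the identity. A nontrivial symmetry with a fixed point in $Q$ is a half-turn. Call a symmetry \emph{small} if it moves all points of $Q$ by at most $10^{-2}$, and let $\mathbb D_0=\{|z|<10^{-4}\}$. Two points of $\mathbb D_0$ with the same image are then related by a small symmetry or by a half-turn.

Small symmetries commute, since otherwise iterated commutators would be nontrivial translations tending to the identity. So they are all translations, or all dilations with one center $z_*\notin Q$. In either case they are translations in a fixed coordinate $\zeta$, equal to $z$ or to $\log(z-z_*)$.

\begin{lemma}\label{dichotomy}
One of the following holds.
\begin{enumerate}
\item[(C)] For arbitrarily large $i$ there are a disc in $\mathbb D_0$ of fixed radius and a number $\sigma_i\ne0$, with $\sigma_i\to0$, such that two points of this disc have the same image under $\phi_i$ exactly when their $\zeta$-coordinates differ by an element of $\Z\sigma_i$.
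\item[(P)] For large $i$ the maps $\phi_i$ extend to the quotient maps of a tower of pillowcases, and infinitely many $f_i$ have degree two.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that there are nontrivial small symmetries arbitrarily close to the identity as $i\to\infty$. Otherwise there are in total only finitely many small symmetries and finitely many half-turns centered in $\mathbb D_0$. So all $\phi_i$ are injective near the closure of some fixed dyadic square $Q_1$. At most $i$ points there are sent to an exceptional point in the first $i$ steps. Hence all but $4i$ of the squares of level $k$ in $Q_1$ eventually have $\tau\ge i$. For $i=k^2$ and large $k$ this contradicts \eqref{markov}.

Suppose that all small symmetries are parallel translations in $\zeta$. Two half-turns centered in $\mathbb D_0$ compose to a small translation. So for each $i$ their centers lie on one line, and a disc on one side of this line gives (C).

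Otherwise $\zeta=z$, and for large $i$ the map $\phi_i$ extends to an elliptic function all of whose deck germs have the form $\pm z+b$. It is therefore the quotient map of a pillowcase. The lattices keep growing by the first paragraph, and (P) follows.
\end{proof}

\subsection{Excluding cylinders}

\begin{lemma}\label{nocyl}
Case \textup{(C)} does not occur.
\end{lemma}

\begin{proof}
Fix a large $i_0$ as in (C) and put $\sigma=|\sigma_{i_0}|$. The constants below do not depend on $i_0$. Since $\phi_{i_0}$ has valence at most $2^{i_0}$, we have $\sigma\ge c2^{-i_0}$.

On the disc in (C), $\phi_{i_0}$ is a univalent function of $\exp(2\pi\sqrt{-1}\,\zeta/\sigma_{i_0})$, defined on an annulus of modulus comparable to $1/\sigma$. The points where $G^{t+i_0}$ fails to converge lie in at most $i_0$ orbits of the translation. Let $\mathcal E$ be the union of the discs of radius $\sigma/i_0$ about them. Its area is at most $C/i_0$.

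By the distortion estimates for long annuli, there are a dyadic square $Q_*$ in this disc, of a fixed level $k_*$, and a punctured hemisphere $X_0\subset S_{n-t-i_0}$ with the following property. Eventually $G^{t+i_0}$ maps a neighborhood of $Q_*\setminus\mathcal E$ into $X_0$, with derivative comparable to $1/\sigma$ and multiplicity at most $C/\sigma$. We apply Proposition~\ref{stack} to $X_0$, and put $i_1=\lfloor R^{0.7}\rfloor$.

Call a square \emph{good} if it has level $\lfloor i/(4A)\rfloor$ and $\tau\ge i$ for some $i\in[i_0,i_1]$. Let $z\in Q_*\setminus\mathcal E$ lie in no good square and on no dyadic line, and let $x\in X_0$ be its image. Let $i\le i_1$ be the largest index with $x\in X_{i-i_0}$. The map $G^{t+i}$ is not injective on the square of level $\lfloor i/(4A)\rfloor$ containing $z$. So Proposition~\ref{stack}(1) gives
\[
D_{i-i_0}(x)\ge Y_i:=c\,\sigma\,2^{i/(4A)}/i_0 .
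\]
Let $\mathcal B_i$ be the union of the squares of level $3i$ that contain such a point $z$ with index $i$. For $i<i_1$, Proposition~\ref{stack}(2) gives
\begin{equation}\label{bad}
|\mathcal B_i|\le C\sigma\exp(i^{0.55})/Y_i\le Ce^{-ci}.
\end{equation}
For $i=i_1$ we eventually have $Y_i>2$. A curve with at most one critical value of an iterate of $G$ on one side has lifts of degree at most two, since no orbit contains two critical points. So the circles in question are essential rel $P_{m+t+i_1}$. Proposition~\ref{stack}(3) and Lemma~\ref{moduli} then give $|\mathcal B_{i_1}|\le Ce^{-ci_1}$ as well.

We partition $Q$ as follows. Outside $Q_*$ we use the squares of level $k_*$. Inside $Q_*$ we use the maximal squares among the good squares, the squares of the sets $\mathcal B_i$, and the squares of level $3i_0$ that meet $\mathcal E$. If $i_0$ is large, the good squares of this partition cover at least half of $Q_*$. Each of them has weight at most $e^{-\xi i_0/2}$ in \eqref{partition}. Hence
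\[
\tfrac12|Q_*|\bigl(1-e^{-\xi i_0/2}\bigr)\le\bigl(e^{2A\xi k_*}-1\bigr)+\frac{C}{i_0}\bigl(e^{6A\xi i_0}-1\bigr)+C\sum_ie^{-ci}\bigl(e^{6A\xi i}-1\bigr).
\]
Dividing by $\xi$ and letting $\xi\to0$, we get $i_0\le C$. This is false for large $i_0$.
\end{proof}

\subsection{Pillowcases}
We are now in case (P), and we consider only large $i$.

Up to a bounded M\"obius map, the $i$-th frame magnifies a spherical disc to unit size. Let this disc have center $b_i$ and radius $\varrho_i$ in the coordinate $z$ of Lemma~\ref{normal}, and let $\eps_i$ be the corresponding parameter. We may assume that all ratios among $1,\varrho_i,|b_i|,\eps_i,\eps_i^2$ converge in $[0,\infty]$. Since the identity maps are quasiconformal, $\eps_i\to0$ either for all $i$ or for none.

The frame is \emph{global} if $\varrho_i\not\to0$. Otherwise we normalize it so that the rest of the sphere collapses to $\infty$. It is \emph{reversing} if $\eps_i\to0$, $|b_i|=O(\varrho_i)$, $\eps_i^2=O(\varrho_i)$ and $\varrho_i=O(\eps_i)$. A reversing frame is \emph{central} if $\varrho_i\asymp\eps_i$. By \eqref{jouk} we have the following.
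\begin{itemize}
\item A global frame is followed by a global frame, and $f_i$ has degree one exactly when $\eps_i\to0$.
\item A reversing frame is followed by the frame of the disc $\{|w|<\eps_i^2/\varrho_i\}$.
\item Any other frame is followed by a non-global frame, and $f_i$ is a polynomial.
\end{itemize}

\begin{lemma}\label{periodic}
Either all late frames are global and $\eps_i\not\to0$, or the following holds. There are arbitrarily late central frames $i<i'$ such that each frame $j$ strictly between them is non-global and has $\max(|b_j|,\varrho_j)/\eps_j\to\infty$.
\end{lemma}

\begin{proof}
The frames cannot all be of the third kind from some point on. Indeed, $\infty$ is a critical value of a quadratic polynomial $f_i$, so it is a corner from then on. It cannot then be a critical point of a later $f_j$. If $\eps_i\not\to0$, some frame is therefore global, and so are all later ones.

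Let $\eps_i\to0$. No frame is global, since infinitely many $f_i$ have degree two. So there are infinitely many reversing frames. Let $i$ be one of them, and let $i'>i$ be the first index with $\max(|b_{i'}|,\varrho_{i'})=O(\eps_{i'})$. The maps $f_j$ with $i<j<i'$ are affine.

Apply Lemma~\ref{trap} with $T=i'-i-1$, taking for $\beta_0$ a circle of large fixed radius in frame $i+1$. If frame $i'$ is not central, then $\Delta_T\subset\{|z|\le C\eps_{i'}\}$ with $C$ independent of this radius. If frame $i$ is not central, then $M\to\infty$ while $\Delta_T$ stays within $O(\eps_{i'})$ of $0$. In both cases the image of $\psi$ misses $\Delta_T$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $p=1$ in the global case and $p=i'-i$ in the central case. A global frame is determined by $z_1,z_2,z_3$. A central frame is determined by the two critical points and a distant $z_j$. So the identity of $S$, from frame $i$ to frame $i+p$, converges to a quasiconformal map $\chi_i$.

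Since the identity commutes with $G$, the same holds for all $j\ge i$, and $\chi_{j+1}f_j=f_{j+p}\chi_j$. Once $f_{j-1}\circ\dots\circ f_i$ has degree at least $8$, its critical values are exactly the four corners. So after increasing $i$ by a multiple of $p$, all $\chi_j$ respect the corners.

Lemma~\ref{affine} gives a linear map $B$ with $B\Lambda_j=\Lambda_{j+p}$. The map $B^{-1}$ acts on $\Lambda_i$ by an integer matrix of determinant at least two. In frame $i$, the iterate $G^p$ converges off a finite set to
\[
L=\chi_i^{-1}\circ f_{i+p-1}\circ\dots\circ f_i .
\]

Suppose that $B^{-1}$ has an eigenvalue $\pm1$. Then all $\Lambda_j$ lie in a fixed discrete family of parallel lines, and so do the centers of the half-turns. Their covolumes tend to $0$, so (C) holds, contrary to Lemma~\ref{nocyl}.

Hence there is no such eigenvalue. The annihilator of $\bigcup_jB^j\Lambda_i$ in the dual lattice is a sublattice on which the transpose of $B^{-1}$ is invertible, so it is trivial. Thus $\bigcup\Lambda_j$ is dense, and $L$ is induced by an affine map with linear part $B^{-1}$. This map is either a saddle or expanding.

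\emph{A saddle is impossible.} In that case $L$ has infinitely many periodic orbits. Choose one that avoids the corners and the finite set above. For a large multiple $N$ of $p$, the map $G^N$ is eventually injective near a small box $[-1,1]^2$ about one of its points. It is uniformly close there to $(u,v)\mapsto(\lambda u,\lambda'v)$, where $|\lambda|>2$ and $|\lambda'|<1/4$. Taking nested subarcs whose images cross the box, we find a point of the side $v=1$ whose $G^N$-orbit stays in the box. This point is not periodic.

Its orbit closure lies in one circle $\T\times\{y\}$ or in one $K_j$. The corresponding angles form a compact invariant set on which multiplication by $2^N$ is injective. An expanding homeomorphism of a compact space has finite domain \cite[Lemma~18.8]{M2}. Applying this to $\omega$-limit sets, we see that all these angles are preperiodic, and hence periodic by injectivity. This is a contradiction.

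\emph{The central case is impossible.} Here $\infty$ is a repelling fixed point of the expanding map $L$. Take a very small Jordan neighborhood $\Omega$ of $\infty$ such that $L$ is injective near $\overline\Omega$ and $\overline\Omega\subset L(\Omega)$. Apply Lemma~\ref{trap} with $\beta_0=G(\partial\Omega)$ and $T=p-1$. The image of $\psi$ is $\Omega$, while $\Delta_T$ converges to the complement of $L(\Omega)$. These sets are disjoint, which is a contradiction.

So the frames are global, $p=1$, and the convergence to $L$ is uniform. An integer matrix of determinant $2$ with real eigenvalues has an eigenvalue of modulus at most $1$. Hence $B^{-1}$ has non-real eigenvalues, and Lemma~\ref{crit2} applies.
\end{proof}

\section{Proofs of Theorems~\ref{main1} and~\ref{main2}}\label{final}

\subsection{Slow mating has bounded geometry}
Put
\[
\Delta=\sup_{k\ge1}\ \limsup_{n\to\infty}\ \max_{2\le m\le n^k}\frac{d_m(0,n)}{n}\in[0,1].
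\]
Fix $k$ and $\eps>0$. If $R$ is large, $m\le R^k$ and $J=\lfloor R^{0.8}\rfloor$, then
\begin{equation}\label{drift}
d_{m+i}(0,J-i)\le(\Delta+\eps)J\qquad(0\le i\le J).
\end{equation}
This follows from the definition of $\Delta$ when $J-i\ge\sqrt J$, and it is trivial otherwise.

Suppose that $\Delta>0$, and let $\eps<\Delta/3$. There are $k$, arbitrarily large $n_0$, and $m_0\le n_0^k$ with $d_{m_0}(0,n_0)\ge(\Delta-\eps)n_0$. Among the pairs with $m+n=m_0+n_0$ and $0\le n\le n_0$, choose one that maximizes $d_m(0,n)-(\Delta-2\eps)n$. Then $R=d_m(0,n)\ge\eps n_0$, and
\[
d_{m+i}(0,n-i)\le R-(\Delta-2\eps)i\qquad(0\le i\le n).
\]
With \eqref{drift}, this gives (a)--(c) of Proposition~\ref{key} with $\eta=3\eps$. Letting $\eps\to0$, we obtain bounded geometry.

Suppose that $\Delta=0$. If the hypothesis of Lemma~\ref{crit1} holds, we are done. Otherwise, for large $K$, let $n$ be the least integer such that $R=d_m(0,n)>K+m^{1/4}$ for some $m$. Then $m\le R^4$ and $d_{m+i}(0,n-i)\le R+i^{1/4}$. By \eqref{drift}, Proposition~\ref{key} applies as $K\to\infty$. So slow mating has bounded geometry in every case.

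\subsection{Proving Theorem~\ref{main1}}
\begin{proof}[Proof of Theorem~\ref{main1}]
\emph{Limits of the maps $h_n$.} By bounded geometry, the annuli $\pi^{-1}(B(x,r)\setminus\overline B(x,r/2))$ have modulus at least $c$ in $S_n$ for all large $n$. Pull them back using Corollary~\ref{tools}(4). Each fiber of $\pi$ is then surrounded by arbitrarily many disjoint nested annuli, each of modulus at least $c/D$ in $S_n$ for all large $n$. Hence every subsequence of $(h_n)$ has a further subsequence converging uniformly to $h\circ\pi$, with $h\colon\Sigma\to\Chat$ continuous and onto.

Choose $n_k\to\infty$ such that $h_{n_k+i}\to\bar h_i\circ\pi$ for every $i\in\Z$. We call $(\bar h_i)$ a \emph{limit chain}. By bounded geometry the two critical points stay apart in $S_n$. So Lemma~\ref{normal} gives quadratic rational maps $f_i$ with
\[
\bar h_{i-1}\circ g=f_i\circ\bar h_i .
\]
The fibers of $\bar h_i$ are connected and have diameter at most $r/10$, and $g$ maps them into fibers of $\bar h_{i-1}$. By Proposition~\ref{shrink} they are points. Thus the $\bar h_i$ are homeomorphisms, and the limit chains form a compact shift-invariant set.

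The map $\bar h_{i+1}\bar h_i^{-1}$ is $2$-quasiconformal. Its Beltrami coefficient $\nu_i$ satisfies $\nu_i=f_i^*\nu_{i-1}$.

\emph{The coefficient $\nu_0$ vanishes.} We follow \cite{Mc}. Suppose that $\nu_0$ is nonzero at a Lebesgue point $\bar h_0(x)$. By Corollary~\ref{tools}(4), for infinitely many $k$ the map $f_{-k+1}\circ\dots\circ f_0$ sends a small neighborhood of this point with bounded degree onto a disc of definite radius. By the Koebe theorem for maps of bounded degree, suitable rescalings of these maps subconverge to a nonconstant holomorphic map. So $\nu_{-k}$ subconverges in measure, on some open set, to a continuous nonvanishing coefficient.

Call a point \emph{regular} for $\nu_i$ if, near it, $\nu_i$ agrees almost everywhere with a continuous nonvanishing coefficient. Passing to a limit of the shifted chains, we get a limit chain in which $\nu_0$ has regular points. A noncritical point is regular for $\nu_i$ exactly when its image is regular for $\nu_{i-1}$.

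Some iterate of $g$ maps any given open set onto $\Sigma$, since this is true for doubling. So for some $N$ all irregular points of $\nu_{-N}$ are postcritical. Every point other than $v_1,v_2$ has a preimage that is neither critical nor postcritical. Hence for $i<-N$ only $v_1$ and $v_2$ can be irregular. These two points are not critical and their images are regular, so they are regular too. We obtain a continuous line field on the sphere, which is impossible.

Therefore $\bar h_1\bar h_0^{-1}$ is conformal. It fixes $0,1,\infty$, so $\bar h_1=\bar h_0$. Thus $\bar h_0$ conjugates $g$ to the rational map $f_1$. The sets $K_i$ have no interior, so $f_1$ is a conformal mating. Its critical orbits are dense by (G0).
\end{proof}

\subsection{Proving Theorem~\ref{main2}}
\begin{proof}[Proof of Theorem~\ref{main2}]
Let $a_1,a_2$ be independent and uniformly distributed. Almost surely their orbits are equidistributed, the parameter rays land, and the $K_i$ are dendrites with H\"older complements \cite{Sm,GSw,GSm,H}. The dynamical ray of angle $\theta_i$ then lands at the critical value \cite{K2}. If a second ray landed there, the orbit of $\theta_i$ would avoid an arc between the two angles \cite[Theorem~7]{BK}. This proves (G0).

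For (G1), each $2^ta_i-a_{i'}$ with $t\ge1$ is uniformly distributed. So the probability that some $t\le k$ is counted is at most $2k2^{-k}$. Now condition on the first $k$ binary digits of $a_{i'}$. The sequence $(2^ta_i)_{t>k}$ is still stationary with uniform marginals, and we count visits to an arc of length $3\cdot2^{-k}$. By the maximal ergodic inequality, the count exceeds $2^{-k/2}n$ for some $n$ with probability at most $3\cdot2^{-k/2}$. The Borel--Cantelli lemma gives (G1).

For (G2), the event at time $t$ depends on two disjoint blocks of $w$ digits and has probability $4^{-w}$. We can choose $c_w\log^2m$ times whose blocks are all disjoint. So the condition fails for a given $m$ with probability at most $4m^2\exp(-c_w'\log^2m)$, which is summable.

For (G3), condition on $a_{i'}$. By Lemma~\ref{thin}, the probability that $\dist(2^ta_i,E_{i'})<2^{-\eps t}$ decays exponentially in $t$. Each of these distances is almost surely positive. So (G3) also follows from the Borel--Cantelli lemma.

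Thus almost every pair is combinatorially generic. Harmonic measure on $\partial\mathcal M$ is the image of Lebesgue measure under $\theta\mapsto c(\theta)$, so Theorem~\ref{main1} gives the conformal mating outside conjugate limbs. In conjugate limbs the rays at $z_1$ and $z_2$ form a closed loop, and no mating exists.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} M.~Aspenberg and M.~Yampolsky, \emph{Mating non-renormalizable quadratic polynomials}, Comm. Math. Phys. 287 (2009).

\bibitem{BK} C.~Bandt and K.~Keller, \emph{Symbolic dynamics for angle-doubling on the circle I}, in Ergodic Theory and Related Topics III, Lecture Notes in Math. 1514, Springer, 1992.

\bibitem{BV} G.~Bl\'e and R.~Valdez, \emph{Mating a Siegel disk with the Julia set of a real quadratic polynomial}, Conform. Geom. Dyn. 10 (2006).

\bibitem{BN} H.~Brezis and H.-M.~Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011).

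\bibitem{D} D.~Dudko, \emph{Matings with laminations}, arXiv:1112.4780.

\bibitem{FZ} Y.~Fu and Y.~Zhang, \emph{Mating Siegel and Thurston quadratic polynomials}, arXiv:2402.17475.

\bibitem{GSm} J.~Graczyk and S.~Smirnov, \emph{Collet, Eckmann and H\"older}, Invent. Math. 133 (1998).

\bibitem{GSw} J.~Graczyk and G.~\'Swi\c atek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000).

\bibitem{HT} P.~Ha\"issinsky and Tan Lei, \emph{Convergence of pinching deformations and matings of geometrically finite polynomials}, Fund. Math. 181 (2004).

\bibitem{H} L.~Huang, \emph{Collet-Eckmann type conditions and conformal welding of unicritical quadratic laminations}, arXiv:2505.02965.

\bibitem{JS} P.~Jones and S.~Smirnov, \emph{Removability theorems for Sobolev functions and quasiconformal maps}, Ark. Mat. 38 (2000).

\bibitem{J} W.~Jung, \emph{Quadratic matings and ray connections}, arXiv:1707.00630.

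\bibitem{Ka} A.~Karlsson, \emph{Non-expanding maps and Busemann functions}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{K1} J.~Kiwi, \emph{Wandering orbit portraits}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{K2} J.~Kiwi, \emph{Combinatorial continuity in complex polynomial dynamics}, Proc. London Math. Soc. 91 (2005).

\bibitem{K3} J.~Kiwi, \emph{Puiseux series dynamics of quadratic rational maps}, Israel J. Math. 201 (2014).

\bibitem{Mc} C.~McMullen, \emph{Complex Dynamics and Renormalization}, Princeton Univ. Press, 1994.

\bibitem{M1} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).

\bibitem{M2} J.~Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem{O} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, github.com/openai/math, 2026.

\bibitem{PM} C.~L.~Petersen and D.~Meyer, \emph{On the notions of mating}, Ann. Fac. Sci. Toulouse Math. 21 (2012).

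\bibitem{PR} F.~Przytycki and S.~Rohde, \emph{Porosity of Collet--Eckmann Julia sets}, Fund. Math. 155 (1998).

\bibitem{Sh} M.~Shishikura, \emph{On a theorem of M.~Rees for matings of polynomials}, in The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

\bibitem{Sm} S.~Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Internat. Math. Res. Notices (2000), no.~7.

\bibitem{St} K.~Strebel, \emph{Quadratic Differentials}, Springer, 1984.

\bibitem{Tan} Tan Lei, \emph{Matings of quadratic polynomials}, Ergodic Theory Dynam. Systems 12 (1992).

\bibitem{Te} O.~Teichm\"uller, \emph{Ein Verschiebungssatz der quasikonformen Abbildung}, Deutsche Math. 7 (1944).

\end{thebibliography}

\end{document}
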